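# P = W for all reductive groups and all smooth projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the P = W conjecture in intersection cohomology for every irreducible component of the $G$-character variety of a smooth complex projective variety, for every connected reductive group $G$. No coprimality, genericity or smoothness of the moduli space is assumed. For curves this is the PI = WI conjecture of de Cataldo and Maulik. We show that the Galois action on the étale cohomology of the character variety lifts to the direct image complex of the Hitchin map, and that the $k$-th perverse cohomology sheaf is pure of weight $2k$.

## 1. Introduction

Let $Y$ be a connected smooth complex projective variety. Let $G$ be a connected reductive group, with a faithful representation $G\subset GL_N$ defined over $\mathbb Q$. Non-abelian Hodge theory [Si2, §§6, 7, 9] gives a homeomorphism
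$$\mathrm{Hom}(\pi_1Y,G)/\!/G\;\cong\;M_{\rm Dol}(Y,G).$$
The right side is the quasi-projective moduli space of semistable $G$-Higgs bundles with vanishing rational Chern classes. The characteristic polynomial of the Higgs field defines the proper Hitchin map
$$h:M_{\rm Dol}(Y,G)\to B=\bigoplus_{i=1}^N H^0(Y,\mathrm{Sym}^i\Omega^1_Y).$$

A homeomorphism of varieties matches irreducible components, since these are the closures of the connected components of the locus of topological manifold points. It also matches intersection complexes [GM]. Fix a reduced irreducible component $X$ of the character variety, and let $M$ be the corresponding component of $M_{\rm Dol}$. We identify their underlying spaces. Put
$$2d=\dim X,\qquad \mathcal I=IC_X[-2d],\qquad K=Rh_*\mathcal I,\qquad \mathcal P^k={}^p\mathcal H^{d+k}K .$$
The group $IH^m(X)=H^m(B,K)$ carries the weight filtration $W$ of the affine variety $X$, and the perverse filtration
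$$P_kIH^m=\mathrm{im}\big(H^m(B,{}^p\tau_{\le d+k}K)\to H^m(B,K)\big).$$
Every version of the Hitchin map gives the same $P$, because each is the affinization of $M$ followed by a finite map.

**Theorem A.** *The number $d$ is an integer, $\dim h(M)=d$, and for all $k,m$,*
$$P_kIH^m(M,\mathbb Q)=W_{2k}IH^m(X,\mathbb Q)=W_{2k+1}IH^m(X,\mathbb Q).$$

This follows from a statement about sheaves. Let $L\subset\mathbb C$ be a number field over which $X$ is defined. Fix a prime $\ell$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

**Theorem B.** *The group $\mathrm{Gal}(\bar L/L)$ acts on the object $K\otimes\mathbb Q_\ell$ of the derived category of $B$, inducing the usual action on $IH^*(X_{\bar L},\mathbb Q_\ell)$. For almost all primes of $L$, a geometric Frobenius acts on $\mathcal P^k$ with eigenvalues of absolute value $q^k$, where $q$ is the norm of the prime.*

**Corollary C.**

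1. *(Curious hard Lefschetz.) An ample class $\eta$ on $M$ induces isomorphisms $\eta^j:\mathrm{Gr}^W_{2d-2j}IH^m(X)\to \mathrm{Gr}^W_{2d+2j}IH^{m+2j}(X)$.*
2. *(Multiplicative decomposition.) If $X$ is rationally smooth, there is a decomposition $Rh_*\mathbb Q=\bigoplus K_k$, with $K_k\cong\mathcal P^k[-d-k]$, for which cup product maps $K_i\otimes K_j$ into $K_{i+j}$.*

**Twisted and parabolic cases.** Let $[C'/H]$ be an orbifold curve, with $H$ finite. Choose a simply connected smooth projective variety $Y'$ with a free $H$-action (Serre). Then $Y=(C'\times Y')/H$ has the same Betti and Dolbeault moduli spaces as the orbifold. So Theorem A covers the twisted $GL_n$ and $SL_n$ character varieties of every degree. It also covers punctured hyperbolic curves with arbitrary local monodromies of finite order.

### Previous results

De Cataldo, Hausel and Migliorini [dCHM] formulated P = W for curves and coprime rank and degree, and proved it in rank two. The coprime $GL_n$ case was proved in [MS1], [HMMS] and [MSY]. Curious hard Lefschetz in that case is due to Mellit [Me].

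The strongest result for general $G$ is due to Su [Su]. It treats punctured curves with generic local monodromy, including coprime $SL_n$. Genericity forces every representation to be irreducible, and strictly semistable points are excluded there. Su also allows generic local monodromies of infinite order, which we do not treat.

For singular character varieties of closed curves, the statement was proposed by de Cataldo and Maulik [dCM, Question 4.1.7]; see also [FM, Conjecture 1.2]. Felisetti and Mauri [FM] proved it for $GL_n$ and $SL_n$ in genus one, and in genus two and rank two. In higher dimension it was known when $\pi_1Y$ is nilpotent, for the component of the trivial representation [BF+]. To our knowledge, Theorem A is new already for untwisted $GL_2$ on curves of genus at least three.

Our starting point was [WWY], which proves that the perverse truncations of rationally smooth Hitchin systems are multiplicative. For coprime $GL_n$ and $SL_n$, Corollary C(2) strengthens this to a multiplicative splitting. Such splittings are conjectured for all Lagrangian fibrations in [Q], where they are studied by other methods.

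### Method

The map $h$ is transcendental on $X$. We show that near infinity it depends only on the growth rates of trace polynomials with rational coefficients (§3). It therefore factors, at infinity, through a limit of Zariski spaces of $L$-schemes, on which the Galois group acts trivially. This produces the action on $K$ (§4). Its weights can then be computed at one general point of each support (§§5–6).

Section 3 builds on the Morgan–Shalen use of valuations and on harmonic maps to buildings [DDW, Pa, KNPS, SS]. Its estimates are versions of those of Simpson [Si1] and Mochizuki [Mo]. Sections 5–6 adapt Ngô's freeness and $\delta$-regularity arguments [N, MS2, dCF+], which also drive [WWY]. We prove the versions we need. No known case of P = W is used.

## 2. Standard inputs

Until $d$ is shown to be an integer, the index $k$ ranges over $\mathbb Z-d$. We write $\omega$ for dualizing complexes.

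**(D) The decomposition theorem** [BBD, Sa1]. There are isomorphisms
$$K\cong\bigoplus_k\mathcal P^k[-d-k],\qquad \mathcal P^k=\bigoplus_Z IC_Z(N_Z^k),$$
compatible with mixed Hodge modules. Here $Z$ runs over finitely many irreducible subvarieties of $B$, called the supports. An ample class $\eta$ gives isomorphisms $\eta^j:\mathcal P^{d-j}\cong\mathcal P^{d+j}$. The pairing $\mathcal I\otimes\mathcal I\to\omega_M(-2d)[-4d]$ and the trace $Rh_*\omega_M\to\omega_B$ give perfect pairings $\langle\ ,\ \rangle$ between $N_Z^k$ and $N_Z^{2d-k}$. Up to sign, $\langle x,\eta^jy\rangle$ polarizes the primitive part of $N_Z^{d-j}$.

**(W) Weights** [Sa2, IM]. Call a Galois representation *mixed* if it has a stable filtration $W$ with $\mathrm{Gr}^W_w$ pure of weight $w$ at almost all primes. Let $j:X'\to\bar X'$ be a compactification of a geometrically irreducible $L$-variety, and let $i:V\to\bar X'$ be the inclusion of an open subset of the boundary. Put $\mathcal I'=IC_{X'}[-\dim X']$. Then the geometric $\ell$-adic groups
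$$H^m(X'),\qquad IH^m(X'),\qquad H^m(V,i^*Rj_*\mathcal I')$$
are mixed. Their weight filtrations come from the rational Hodge-theoretic weight filtrations on the Betti groups. Their weights are at most $2m$.

For the last bound, recall that $\mathcal I'$ is a summand of the direct image of the constant sheaf from a resolution with normal crossing boundary. On the resolution, $H^a(V,i^*R^bj_*\mathbb Q_\ell)$ has weights at most $2a+2b$.

## 3. The Hitchin map at infinity

### 3.1. Harmonic norms

Let $C$ be a compact Riemann surface with a conformal metric, universal cover $\tilde C$ and fundamental group $\Gamma$. A *spectral datum* is a polynomial $b=T^N+b_1T^{N-1}+\dots+b_N$ with $b_i\in H^0(C,K_C^i)$. Away from a finite set, its roots are locally holomorphic 1-forms $\lambda_1,\dots,\lambda_N$, with repetitions allowed. We write $b=0$ for $T^N$.

A *valued field* means a field $F\supset\mathbb Q$ with a real non-archimedean absolute value that is trivial on $\mathbb Q$. A basis $(e_i)$ is *orthogonal* for a norm if $\|\sum c_ie_i\|=\max|c_i|\,\|e_i\|$.

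**Definition 3.1.** Let $\rho:\Gamma\to GL(V)$ be an $N$-dimensional representation over a valued field. A *harmonic norm with datum $b$* is a family of norms $\|\cdot\|_z$ on $V$, defined for $z\in\tilde C$ outside the preimage of a finite set $\Sigma\subset C$, such that:

- $\|\rho(\gamma)v\|_{\gamma z}=\|v\|_z$;
- $\log\|v\|_z$ is Lipschitz in $z$, uniformly in $v\ne0$;
- near each $z$ there is a basis $(e_i)$, orthogonal for all nearby norms, such that $H_i=\log\|e_i\|$ satisfies $dH_i=-2\,\mathrm{Re}\,\lambda_i$.

Harmonic norms extend to valued extensions of $F$. They induce norms on exterior powers, with orthogonal bases $e_I$. The functions $\log\|e_I\|=H_I:=\sum_{i\in I}H_i$ are harmonic.

**Lemma 3.2.** *The datum of a harmonic norm depends only on the character of $\rho$. It is zero if and only if $|\mathrm{tr}\,\rho(\gamma)|\le1$ for all $\gamma$.*

*Proof.* We use repeatedly that a bounded subharmonic function on $C\setminus\Sigma$ is constant.

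*Two norms on one representation.* Take harmonic norms with data $b,b'$ and local bases related by $e_j=\sum_i g_{ij}e_i'$. Let $\sigma_a(z)$ be the logarithm of the operator norm of the identity of $\Lambda^aV$, from the first norm to the second. It is $\Gamma$-invariant and Lipschitz. Locally
$$\sigma_a=\max_{|I|=|J|=a}\big(\log|\det g_{IJ}|+H'_I-H_J\big).$$
So $\sigma_a$ is subharmonic, hence constant.

Fix $z_0$ and apply Gaussian elimination to $g$. At each step choose a pivot of maximal weighted size $|g_{ij}|e^{H_i'(z_0)-H_j(z_0)}$. The row and column operations are then isometries at $z_0$. If the successive pivots are in positions $(i_a,j_a)$, the sets $I=\{i_1,\dots,i_a\}$ and $J=\{j_1,\dots,j_a\}$ therefore attain the maximum defining $\sigma_a(z_0)$.

By the maximum principle, $H'_I-H_J$ is constant near $z_0$ for each $a$. Subtracting consecutive identities gives $\lambda'_{i_a}=\lambda_{j_a}$ for all $a$. Hence $b=b'$.

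*Subrepresentations.* Let $V'\subset V$ be invariant of dimension $a$, and let $w$ generate $\Lambda^aV'$. Locally write $w=\sum w_Ie_I$. The function
$$u=\log\|w\|=\max_I(\log|w_I|+H_I)$$
is subharmonic, and changes by additive constants under $\Gamma$. Subtract a harmonic function on $\tilde C$ with the same periods. The difference is constant, so $u$ is harmonic.

An index $I$ attaining the maximum at $z_0$ therefore attains it near $z_0$. Thus $V'$ has a basis $e_i'=e_i+\sum_{j\notin I}c_{ij}e_j$, for $i\in I$, with $|c_{ij}|\,\|e_j\|\le\|e_i\|$ near $z_0$. Replacing $e_i$ by $e_i'$ preserves orthogonality and lengths. So the induced norms on $V'$ and $V/V'$ are harmonic, and $b$ is the product of their data. The character determines the composition factors, which proves the first assertion.

*Bounded traces.* If $b=0$, the norm is independent of $z$. It is then invariant, and traces have absolute value at most 1.

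Conversely, suppose that all traces have absolute value at most 1. Enlarge $F$ to be algebraically closed and spherically complete. By Newton's identities all eigenvalues have absolute value at most 1, so we may assume $\rho$ is irreducible. Burnside's theorem and nondegeneracy of the trace form show that $\rho(\Gamma)$ is bounded. Hence it preserves a norm. That norm has an orthogonal basis by spherical completeness, and the constant family is harmonic with datum 0. ∎

### 3.2. Limits of harmonic bundles

Fix a nonprincipal ultrafilter $\mathcal U$ and real numbers $r_n\ge n$. On complex sequences with $\log|c_n|\le O(r_n)$, put $|c|=\lim_{\mathcal U}|c_n|^{1/r_n}$. The quotient by $\{|c|=0\}$ is a valued field $F$.

**Lemma 3.3.** *Let $(E_n,\theta_n)$ be harmonic bundles of rank $N$ on $C$, with monodromies $\rho_n$. Suppose the characteristic polynomials of $\theta_n/r_n$ converge to $b$. Then $(\mathrm{tr}\,\rho_n)_n$ is the character of a representation over $F$ that has a harmonic norm with datum $b$.*

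*Proof.* We drop the index $n$. Locally write $\theta=r\phi\,dz$. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is the Chern connection. For a holomorphic endomorphism $s$ commuting with $\phi$, Hitchin's equation gives
$$\partial_z\partial_{\bar z}|s|^2=|\nabla_zs|^2+r^2|[\phi^*,s]|^2.\tag{1}$$
We also use Henrici's inequality for matrices:
$$|s|^2\le\textstyle\sum|\text{eigenvalues of }s|^2+O(|[s^*,s]|).\tag{2}$$

*Step 1: the limit norms.* By (1),
$$\partial_z\partial_{\bar z}\log|\phi|^2\ge r^2|[\phi^*,\phi]|^2/|\phi|^2.$$
At a maximum of $|\theta|$ on $C$, the left side is bounded above independently of $n$. With (2), this gives $\phi=O(1)$ everywhere. So $\log|v|$ is $O(r)$-Lipschitz for every nonzero flat section $v$ on $\tilde C$.

Let $V$ be the space of sequences of flat sections with $\log|v_n|\le O(r_n)$ at one point, modulo those with $\lim_{\mathcal U}|v_n|^{1/r_n}=0$. Then $V\cong F^N$ is a representation with the required character. The norms $\|v\|_z=\lim_{\mathcal U}|v_n(z)|^{1/r_n}$ are equivariant and Lipschitz.

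It remains to find the local bases. Work on a disc where the distinct roots $\lambda_i(z)\,dz$ of $b$ do not collide, and shrink it as needed.

*Step 2: the spectral projectors.* Let
$$\pi_i=\frac1{2\pi \sqrt{-1}}\oint(\zeta-\phi)^{-1}d\zeta,$$
integrated around $\lambda_i$. This projector is holomorphic, and the resolvent is bounded on the contour. Taking the commutator with $\pi_i^*$ under the integral gives $|[\pi_i,\pi_i^*]|=O(|[\phi^*,\pi_i]|)$.

For any projector $\pi$, a block matrix computation gives
$$|\pi-\pi^*|\le|[\pi,\pi^*]|,\qquad |\pi-\pi^*|^2=2(|\pi|^2-\mathrm{rk}\,\pi).$$
By (1), the bounded function $w=|\pi_i-\pi_i^*|^2$ therefore satisfies
$$\partial_z\partial_{\bar z}w\ge|\nabla_z\pi_i|^2+c_0r^2w$$
for a constant $c_0>0$. Comparison with the radial solution of $\partial_z\partial_{\bar z}u=c_0r^2u$ shows that $w$ is exponentially small on a smaller disc. Integrating the inequality against a cutoff then bounds $\nabla\pi_i$. Thus, for some $\epsilon>0$,
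$$\sup|\pi_i-\pi_i^*|+\|\nabla\pi_i\|_{L^2}=O(e^{-2\epsilon r}).\tag{3}$$

*Step 3: the remainder.* Put $\psi=\phi-\sum\lambda_i\pi_i$. It is bounded and holomorphic, it commutes with $\phi$, and its eigenvalues tend to 0. Integrating (1) against a cutoff gives $[\phi^*,\psi]\to0$ in $L^2$. By (3), $[\psi^*,\psi]\to0$ in $L^2$. By (2), $\psi\to0$ in $L^2$. Since $|\psi|^2$ is subharmonic by (1), $\psi\to0$ locally uniformly.

*Step 4: parallel transport.* Let $v$ be flat and put $v_i=\pi_iv$. Along a unit speed path $z(u)$, Steps 2 and 3 give
$$\tfrac{d}{du}|v_i|=-r\big(2\,\mathrm{Re}(\lambda_i\dot z)+o(1)\big)|v_i|+O\big(|\nabla\pi_i|+e^{-\epsilon r}\big)|v|.\tag{4}$$
Here we used $[\pi_i,\phi^*]=[\pi_i-\pi_i^*,\phi^*]$.

By (3) and $r_n\ge n$, the function $\sum_{n\gg0}\sum_ie^{\epsilon r_n}|\nabla\pi_{n,i}|$ is integrable. So it is integrable on almost every horizontal and vertical segment. Take a small square around any given point of the disc, and a point $z_0$ on a good horizontal segment. A dense set of points $z$ of the square is joined to $z_0$ by paths of length at most $\delta$ on which $\int|\nabla\pi_i|=O(e^{-\epsilon r})$. We can make $\delta$ as small as we like.

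Let $Ar$ bound both the Lipschitz constant of $\log|v|$ and the coefficient of $|v_i|$ in (4). Put $H_i=-2\,\mathrm{Re}\int_{z_0}^z\lambda_i\,dz$. Integrating (4) gives
$$|v_i(z)|=e^{r(H_i(z)+o(1))}|v_i(z_0)|+O(e^{(3A\delta-\epsilon)r})\,|v(z)|.$$
Choose $\delta$ with $3A\delta<\epsilon$. Since $|v|$ is comparable to $\max_i|v_i|$, we obtain
$$\|v\|_z=\max_i\ e^{H_i(z)}\lim_{\mathcal U}|\pi_iv(z_0)|^{1/r}.$$
By continuity this holds on the whole square. The flat sections through orthonormal bases of the spaces $\mathrm{im}\,\pi_i(z_0)$ form the required basis. ∎

### 3.3. Growth rates determine the Hitchin map

Return to $X$. Let $\mathcal A$ be the $\mathbb Q$-algebra generated by the functions $\mathrm{tr}\,\rho(\gamma)$, for $\gamma\in\pi_1Y$. It is finitely generated, and traces generate the coordinate ring of the $GL_N$-character variety (Procesi). Let $r>0$ act on $B$ by $r\cdot(b_i)=(r^ib_i)$.

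**Proposition 3.4.** *Let $x_n,x_n'\in X(\mathbb C)$ and $r_n,r_n'\to\infty$. Suppose that for every $a\in\mathcal A$,*
$$\lim r_n^{-1}\log|a(x_n)|=\lim r_n'^{\,-1}\log|a(x_n')|=:v(a)\in[-\infty,\infty).$$
*Then $r_n^{-1}\cdot h(x_n)$ and $r_n'^{\,-1}\cdot h(x_n')$ converge to the same point $b\in B$. If $b=0$, then $v\le0$.*

*Proof.* Harmonic bundles restrict to harmonic bundles on smooth curves $C\subset Y$. A point of $B$ is determined by its restrictions to these curves. We pass to subsequences freely, so that Lemma 3.3 applies.

Suppose $r_n^{-1}\cdot h(x_n)$ is unbounded. Then there are $R_n$ with $R_n/r_n\to\infty$ and $R_n^{-1}\cdot h(x_n)\to b\neq0$. At the scale $R_n$, all limit traces have absolute value at most 1. Lemmas 3.2 and 3.3 give $b|_C=0$ for every $C$, a contradiction. So both sequences are bounded.

Let $b,b'$ be subsequential limits, and let $F,F'$ be the corresponding valued fields. The maps $\mathcal A\to F$ and $\mathcal A\to F'$ induce the same seminorm $e^v$. So $F$ and $F'$ are valued extensions of one field, the fraction field of $\mathcal A/\{v=-\infty\}$. Any two valued extensions of a valued field embed over it in a common one. There, the two limit representations of $\pi_1C$ have the same character. Lemma 3.2 gives $b|_C=b'|_C$ for every $C$, so $b=b'$.

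For the last assertion, apply Lemma 3.2 to a curve with $\pi_1C\to\pi_1Y$ surjective. ∎

## 4. The Galois action

In this section $\mathcal F$ is a shift or Tate twist of $\mathbb Q_\ell$, $\mathcal I\otimes\mathbb Q_\ell$ or $\omega_X$. These complexes have standard $\mathbb Z_\ell$-forms defined over $L$. The forms are topological invariants of $X$ [GM], so their direct images under $h$ are constructible and invariant under scaling.

**Proposition 4.1.** *The group $\mathrm{Gal}(\bar L/L)$ acts on each $Rh_*\mathcal F$, with the following properties.*

- **(G1)** *Morphisms $\mathcal F\to\mathcal F'$ and pairings $\mathcal F\otimes\mathcal F'\to\mathcal F''$ defined over $L$ induce equivariant morphisms and pairings.*
- **(G2)** *The induced action on $H^*(X,\mathcal F)$ is the usual one.*
- **(G3)** *The trace $Rh_*\omega_X\to\omega_B$ is invariant.*
- **(G4)** *Each stalk $H^m(M_b,\mathcal I)\otimes\mathbb Q_\ell$ is mixed of weights at most $2m$, and its weight filtration is defined over $\mathbb Q$.*

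*Proof.* We add one variable, so that all of $B$ appears at infinity. Put
$$X'=X\times\mathbb G_m,\qquad B'=B\times\mathbb R,\qquad h'(x,t)=(h(x),\log|t|).$$
Let $\mathbb R_{>0}$ act on the factor $\mathbb R$ with weight one. Compactify $B'$ by the sphere $S=(B'\setminus0)/\mathbb R_{>0}$. We identify $B=B\times\{1\}$ with an open hemisphere of $S$.

*Step 1: a tower of compactifications.* Choose generators $a_0=1,a_1,\dots$ of $\mathcal A'=\mathcal A[t^{\pm1}]$, consisting of $1$, $t^{\pm1}$ and finitely many traces. The function $\mu=\max|a_i|$ is proper on $X'(\mathbb C)$, because $h$ is proper and factors continuously through the $GL_N$-character variety.

For $a\in\mathcal A'$ and integers $e,e'\ge0$, $e''>0$, consider the morphism from $X'$ to projective space with homogeneous coordinates
$$\big[(a^{e''}a_i^{e'})_i:(a_i^{e})_i\big].$$
There are countably many such morphisms. Taking closures of graphs, choose a tower $\cdots\to\bar X_2\to\bar X_1$ of projective compactifications of $X'$ over $L$, on which each of them eventually extends. Put $D_n=\bar X_n\setminus X'$ and
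$$\hat X=\varprojlim\bar X_n(\mathbb C),\qquad \partial=\varprojlim D_n(\mathbb C),\qquad \mathcal Z=\varprojlim|D_n|.$$
Here $|D_n|$ is the Zariski space of the $L$-scheme $D_n$.

The space $\hat X$ is compact and metrizable, and contains $X'(\mathbb C)$ as a dense open set. The natural map $\varpi:\partial\to\mathcal Z$ is continuous. It is surjective because every countable extension of $L$ embeds in $\mathbb C$ over $L$.

*Step 2: the map $h'$ extends to $\hat X$, and on $\partial$ it factors through $\mathcal Z$.* For $a\in\mathcal A'$ and $\kappa\in\mathbb Q$, the function $|a|/\mu^\kappa$ extends continuously to a map $\bar X_n(\mathbb C)\to[0,\infty]$ for $n\gg0$. By construction, the loci where it equals $0$ or $\infty$ are closed $L$-subvarieties. For $z\in\partial$ put
$$v_z(a)=\inf\{\kappa:(|a|/\mu^\kappa)(z)=0\}=\sup\{\kappa:(|a|/\mu^\kappa)(z)=\infty\}.$$
The two expressions agree because $\mu(z)=\infty$. We have $v_z(a)<\infty$, and $\log|a(x)|/\log\mu(x)\to v_z(a)$ as $x\to z$.

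The number $v_z(a)$ depends only on $\varpi(z)$. It is continuous on $\mathcal Z$, since the sets $\{v(a)\le\kappa\}$ and $\{v(a)\ge\kappa\}$ are intersections of closed sets.

By Proposition 3.4, the points $(\log\mu(x))^{-1}\cdot h'(x)$ converge as $x\to z$. Their limit $\beta(v_z)$ depends only on $v_z$. It is nonzero because $\max_i v_z(a_i)=1$.

The function $\beta$ is continuous for pointwise convergence. Indeed, if $v_{z_j}\to v_z$, choose $x_j\in X'(\mathbb C)$ sufficiently close to $z_j$. Then apply Proposition 3.4 to $(x_j)$ and a sequence tending to $z$.

We obtain a continuous map $\nu:\mathcal Z\to S$. The maps $h'$ and $\nu\varpi$ glue to a continuous map $\hat X\to B'\cup S$.

Write $\mathcal F$ also for its pullback to $X'$. Let $j$ and $i$ be the inclusions of $X'(\mathbb C)$ and $\partial$ in $\hat X$. On $B'\setminus0$, the complex $Rh'_*\mathcal F$ is the pullback of a complex $T(\mathcal F)$ on $S$. Proper base change gives
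$$T(\mathcal F)=R\nu_*\,R\varpi_*\,i^*Rj_*\mathcal F.\tag{5}$$

*Step 3: comparison with the étale topology.* Form the inverse limits of the étale topoi of the $\bar X_{n,\bar L}$ and of the $D_{n,\bar L}$ [SGA4, VI.8]. We again have morphisms $j$ and $i$, and a morphism $\varpi_{\text{ét}}$ from the boundary topos to $\mathcal Z$. The Galois group acts on these topoi, and $\varpi_{\text{ét}}$ is invariant because $\mathcal Z$ is built from $L$-schemes.

Let $\mathcal F_e$ be the derived reduction modulo $\ell^e$ of the $\mathbb Z_\ell$-form of $\mathcal F$. The Galois group acts on the source of the comparison map
$$R\varpi_{\text{ét}*}\,i^*Rj_*\mathcal F_e\longrightarrow R\varpi_*\,i^*Rj_*\mathcal F_e^{\rm an}.\tag{6}$$

We claim that (6) is an isomorphism. The preimages of Zariski open sets $V\subset D_n$ form a basis of $\mathcal Z$. Over such a preimage, the cohomology of the source is the colimit of the corresponding groups at the levels $n'\ge n$ [SGA4, VI.8.7]. By proper base change, every transition map is an isomorphism. So this cohomology is $H^*(V_{\bar L},i_n^*Rj_{n*}\mathcal F_e)$.

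By proper base change for $\hat X\to\bar X_n(\mathbb C)$, the cohomology of the target is $H^*(V(\mathbb C),i_n^*Rj_{n*}\mathcal F_e)$. Artin's comparison theorem identifies the two groups. This proves the claim.

The construction takes place in the derived category of inverse systems indexed by $e$. Apply $R\nu_*$ and then $R\varprojlim_e$. Since $T(\mathcal F)$ is constructible over $\mathbb Z_\ell$, it is the derived limit of its reductions. Inverting $\ell$, we get by (5) a Galois action on $T(\mathcal F)$.

The functors used are lax monoidal, and (6) and the Galois action respect these structures. So the action on $T$ satisfies (G1). By construction, the maps
$$H^*(X'_{\bar L},\mathcal F)\to H^*(D_{1,\bar L},i_1^*Rj_{1*}\mathcal F)=H^*(S,T(\mathcal F))\tag{7}$$
are equivariant.

*Step 4: trace and stalks.* Since $S$ is compact, Verdier duality identifies morphisms $T(\omega_{X'})\to\omega_S[1]$ with linear forms on $H^{-1}(S,T(\omega_{X'}))$. Up to sign, the trace of $h'$ corresponds to
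$$H^{-1}(D_1,i_1^*Rj_{1*}\omega_{X'})\to H^0_c(X',\omega_{X'})\to\mathbb Q_\ell .$$
This form is Galois invariant, so the trace of $h'$ is invariant.

For $b\in S$, choose neighbourhoods $U'\Subset U$ whose cohomology computes the stalk $T(\mathcal I)_b$. The space $\mathcal Z$ is quasi-compact, being a limit of noetherian spectral spaces. So the preimage of some Zariski open $V\subset D_n$ lies between $\nu^{-1}(\overline{U'})$ and $\nu^{-1}(U)$. The restriction map
$$H^m(V,i_n^*Rj_{n*}\mathcal I)\to \mathcal H^m(T(\mathcal I))_b$$
is then surjective. It is defined over $\mathbb Q$ and is equivariant over $\mathbb Q_\ell$. By (W), the stalks of $T(\mathcal I)$ have the properties in (G4).

*Step 5: removing the extra variable.* On the hemisphere $B$ we have
$$T(\mathcal F)|_B=Rh_*\mathcal F\ \oplus\ \tau\cdot Rh_*\mathcal F(-1)[-1],$$
where $\tau\in H^1(\mathbb G_m,\mathbb Q_\ell(1))$ is the Kummer class. Multiplication by $\tau$ is defined over $L$, so it is equivariant. Hence the Galois action is triangular. The second summand is stable, the first inherits an action as a quotient, and multiplication by $\tau$ identifies these two actions.

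This defines the action on $Rh_*\mathcal F$. The projection onto $Rh_*\mathcal F$ is restriction to real positive $t$. It is split surjective, multiplicative and defined over $\mathbb Q$. So (G1) and (G4) pass to the quotient, and (7) gives (G2). On the second summand, the trace of $h'$ is the trace of $h$. This gives (G3). ∎

## 5. Torus actions near a Hitchin fibre

For $U\subset B$ open, write $M_U=h^{-1}(U)\cap M$.

**Proposition 5.1.** *Let $Z\subset h(M)$ be an irreducible subvariety of dimension $s$, let $b\in Z$ be general, and let $U$ be a small ball around $b$. Then $(S^1)^{2s}$ acts continuously on $M_U$, preserving $h$. Moreover there are classes $\alpha_1,\dots,\alpha_{2s}\in H^1(M_U,\mathbb Q)$ that pull back, under every orbit map, to the standard basis of $H^1((S^1)^{2s})$.*

*Proof.* For $b'\in h(M)$, let $Y_{b'}\subset T^*Y$ be the reduced spectral variety, that is, the set of joint eigenvalues of the Higgs field. It is finite over $Y$. Let $Y_{b'}^\circ$ be its part over the open set where the number of sheets is maximal. Let $\lambda$ be the tautological 1-form on $T^*Y$. On the local sheets of $Y^\circ_{b'}$ it restricts to the distinct eigenforms $\lambda_i$, which have multiplicities $m_i$.

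Since $b$ is general, the following hold for $b'\in Z$ near $b$:

- the $\lambda_i$ vary holomorphically with $b'$;
- specialization $H^1(Y_b,\mathbb R)\to H^1(Y_{b'},\mathbb R)$ is an isomorphism;
- every connected component of $M_U$ meets $M_{b'}$.

*Step 1: real periods are coordinates on $Z$.* Holomorphic forms on smooth projective varieties are closed. Applying this to resolutions shows that $d\lambda$ vanishes on every stratum of $Y_{b'}$. By Stokes' theorem on a semialgebraic triangulation, integration of $\lambda$ defines a class $[\lambda]\in H^1(Y_{b'},\mathbb C)$.

Resolve the total space of the family $(Y_{b'})_{b'\in Z}$. The resolution is smooth over $Z$ near $b$, and $d\lambda$ vanishes on its fibres. For $0\ne\delta\in T_bZ$, contracting $d\lambda$ with local lifts of $\delta$ therefore gives a well-defined holomorphic 1-form on the fibre over $b$.

On the sheets of $Y_b^\circ$ this form is the derivative $\delta\lambda_i$. It is nonzero, because $\delta$ is the derivative of $\prod(T-\lambda_i)^{m_i}$. So it has a period with nonzero real part, along a loop that we may take in $Y_b^\circ$.

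Hence there are loops $\gamma_1,\dots,\gamma_{2s}$ in $Y_b^\circ$ whose continuations to $Y^\circ_{b'}$ give real local coordinates $b'\mapsto\mathrm{Re}\int_{\gamma_j}\lambda$ on $Z$.

*Step 2: the action.* Let $p:\mathfrak{gl}_N\to\mathfrak g$ be the orthogonal projection for the trace form. It is $G$-equivariant. Let $(E,\theta)$ be a $G$-Higgs bundle. A locally constant function $\varphi$, defined near the spectrum of $\theta$ over an open set of $Y$, gives a holomorphic endomorphism $\varphi(\theta)$ of the associated vector bundle. It is a linear combination of spectral projectors. The section $p(\varphi(\theta))$ of $\mathrm{ad}\,E$ commutes with $\theta$.

At a point of $Y$, choose a Cartan subalgebra $\mathfrak t$ containing the semisimple parts of the components of $\theta$. In a weight basis, $\varphi(\theta)$ is diagonal, and $p(\varphi(\theta))$ is its orthogonal projection to the rational subspace $\mathfrak t$. Hence the sections $p(\varphi(\theta))$ commute with each other. There is also an integer $e>0$, depending only on $G\subset GL_N$, such that $e\,p(\varphi(\theta))$ is semisimple with integer eigenvalues whenever $\varphi$ is integer-valued.

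Since $Y_b\to Y$ is finite, a basis of $H^1(Y_b,\mathbb Z)$ is represented by Čech cocycles on a finite open cover pulled back from $Y$. After shrinking the cover, these cocycles extend to a neighbourhood of $Y_b$ in $T^*Y$. That neighbourhood contains all spectral varieties over $U$. By linearity we get a cocycle $(\varphi^\xi_{aa'})$ for every $\xi\in H^1(Y_b,\mathbb R)$. Reglue $(E,\theta)$ by the automorphisms
$$\exp\big(2\pi\sqrt{-1}\,e\,p(\varphi^\xi_{aa'}(\theta))\big).$$
This operation is additive in $\xi$ and trivial for integral $\xi$. It preserves $h$ and the Chern classes.

It also preserves semistability. Given a $\theta$-invariant rational parabolic reduction, we can choose $\mathfrak t$ inside the parabolic subalgebra. So the regluing preserves the reduction. The degrees of the reduction vary continuously with $\xi$, and are therefore constant.

The construction works in analytic families. It thus defines a continuous action of the torus $H^1(Y_b,\mathbb R)/H^1(Y_b,\mathbb Z)$ on the part of $M_{\rm Dol}$ over $U$. The torus is connected, so it preserves irreducible components and acts on $M_U$.

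*Step 3: the classes.* Write $M_U=R_U/\!/G$, where $R_U$ parametrizes Higgs bundles framed at a point [Si2, §9]. By Luna's slice theorem, the Leray sheaves of the map from the homotopy quotient to $M_U$ have stalks $H^*(BH,\mathbb Q)$, with $H$ reductive. Hence $H^1_G(R_U,\mathbb Q)=H^1(M_U,\mathbb Q)$.

Let $\gamma$ be one of the loops $\gamma_j$. The generalized eigenspaces for the eigenvalues near $\gamma$ form an equivariant vector bundle $E_\gamma$ on $R_U\times S^1$. Put
$$\alpha_\gamma=\int_{S^1}c_1(E_\gamma)\in H^1(M_U,\mathbb Q).$$

Fix a connected component of $M_U$. Evaluating $\alpha_\gamma$ on orbits gives a linear form $\xi\mapsto\alpha_\gamma(\xi)$, independent of the orbit. We compute it at a point $(E,\theta)$ over any $b'\in Z$ near $b$.

Let $\pi_i$ be the spectral projectors on the sheets of $Y^\circ_{b'}$. The numbers $Q_{ij}=\mathrm{tr}(\pi_i\,p(\pi_j))$ are continuous and rational, hence locally constant. They define an operator $Q$ on $H^1(Y_{b'}^\circ,\mathbb R)$. The semisimple part $\sum\lambda_j\pi_j$ of $\theta$ takes values in $\mathrm{ad}\,E$, so $p$ fixes it. Therefore
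$$\textstyle\sum_jQ_{ij}\lambda_j=m_i\lambda_i.\tag{8}$$

Take $\xi$ integral. Along the orbit $(u\xi)_{0\le u\le1}$, the line bundle $\det E_\gamma$ is reglued on the sheet $i$ by
$$\exp\Big(2\pi\sqrt{-1}\,eu\sum_jQ_{ij}\varphi^\xi_{aa'}(\lambda_j)\Big).$$
Its degree on the resulting two-torus is $\alpha_\gamma(\xi)=\pm e\int_\gamma Q\xi$. By linearity this formula holds for all real $\xi$.

Now take the $\xi$ that specializes to $\mathrm{Re}[\lambda]\in H^1(Y_{b'},\mathbb R)$. If $m_\gamma$ is the multiplicity along $\gamma$, then (8) gives
$$\alpha_\gamma(\xi)=\pm e\,m_\gamma\,\mathrm{Re}\int_{\gamma}\lambda\qquad\text{(the period on }Y_{b'}).$$
By Step 1, as $b'$ varies, the image of the linear map $\xi\mapsto(\alpha_{\gamma_j}(\xi))_j$ contains an open subset of $\mathbb R^{2s}$. So this map is surjective.

Choose a subtorus of dimension $2s$ on whose Lie algebra the map is bijective, and take suitable rational combinations of the $\alpha_{\gamma_j}$. Doing this on each connected component of $M_U$ proves the proposition. ∎

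## 6. Proof of the theorems

### 6.1. The summands of $K$

**Lemma 6.1.** *For $b\in B$, we have $H^m(M_b,\mathcal I)=0$ for $m>2d$. If $H^{2d}(M_b,\mathcal I)\ne0$, then $d$ is an integer, and this group has Hodge type $(d,d)$ for the complex structure of $M$.*

*Proof.* Let $A\subset M$ be closed and algebraic for both complex structures. A projective subvariety of $A$ has nonzero fundamental class in $H_*(A)$, since $\eta$ is ample. But $A$ is homeomorphic to an affine variety, so it has no homology above degree $\dim A$. Hence $2\dim(A\cap M_b)\le\dim A$.

The closure $A_i$ of the support of $\mathcal H^i\mathcal I$ is algebraic for both structures. For $i>0$ we have $\dim A_i<2d-i$. So $H^a(M_b,\mathcal H^i\mathcal I)=0$ when $i>0$ and $a+i\ge2d$.

For $m\ge2d$, the group $H^m(M_b,\mathcal I)$ is therefore a quotient of $H^m(M_b,\mathcal H^0\mathcal I)$. The latter is the cohomology of the preimage of $M_b$ in the normalization of $M$. This is a projective variety of dimension at most $d$, and the lemma follows. ∎

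Fix a support $Z$ and a general point $b\in Z$. Put $s=\dim Z$ and $c=d-s$. Let $N^k$ be the fibre of $N_Z^k$ at $b$. It is a canonical rational subquotient of $H^{k+c}(M_b,\mathcal I)$. By Lemma 6.1 and relative hard Lefschetz,
$$N^k=0\quad\text{unless}\quad c\le k\le 2d-c=c+2s.\tag{9}$$

Take $U$, the torus and the classes $\alpha_j$ from Proposition 5.1. The complex $\mathcal I$ is canonically equivariant, by topological invariance. Pullback along the action gives a coaction
$$K|_U\to H^*((S^1)^{2s})\otimes K|_U.$$
Its degree one components are anticommuting operators $\iota_i:K|_U\to K|_U[-1]$. The same construction applies to $Rh_*\mathbb Q$. Pullback respects cup products, so the $\iota_i$ satisfy the Leibniz rule. Hence
$$\iota_i\alpha_j+\alpha_j\iota_i=\iota_i(\alpha_j)=\delta_{ij}.$$

These operators act on perverse cohomology and respect the decomposition by supports. So $N=\bigoplus N^k$ is a graded module over a Clifford algebra, with $\alpha_j$ of degree $1$ and $\iota_i$ of degree $-1$. Any such module has the form $\Lambda(\alpha_1,\dots,\alpha_{2s})\otimes\bigcap\ker\iota_i$. By (9), the second factor lies in degree $c$. Thus
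$$N^k=\Lambda^{k-c}(\alpha_1,\dots,\alpha_{2s})\otimes N^c.\tag{10}$$
The same argument applies, after extending scalars, to any classes $\alpha_j$ with $\iota_i(\alpha_j)=\delta_{ij}$.

In particular $N^{2d-c}\ne0$, so $d$ is an integer by Lemma 6.1. Also, the lowest stalk degree in which $N$ occurs is $2c$. For $Z=h(M)$, the space $N$ is the whole stalk, and that degree is 0. Hence $\dim h(M)=d$.

### 6.2. Proof of Theorem B

Proposition 4.1 gives the action. Every automorphism of $K$ acts on each $IC_Z(N^k_Z)$. Choose one general point in each support. By (G4), each corresponding $N^k\otimes\mathbb Q_\ell$ is mixed, and its weight filtration is defined over $\mathbb Q$.

Let $\Phi$ be a geometric Frobenius at a prime of norm $q$ that is good for these finitely many representations, and for $H^2(X)$ and $IH^*(X)$. Extend scalars to $\overline{\mathbb Q}_\ell$. A generalized eigenvector *has weight $w$* if its eigenvalue has absolute value $q^{w/2}$. By (G1), cup product adds weights. By (G1) and (G3),
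$$\langle\Phi x,\Phi y\rangle=q^{2d}\langle x,y\rangle\qquad(x\in N^k,\ y\in N^{2d-k}).\tag{11}$$

An endomorphism of $IC_Z(N_Z^k)$ is determined by its action on the fibre $N^k$. So it suffices to prove that each $N^k$ has weight $2k$.

*Step 1: the support $h(M)$.* Here $N^k=H^k(M_b,\mathcal I)$ has weights at most $2k$, by (G4). Applying this bound to $N^{2d-k}$ and using (11) gives the opposite bound. So $N^k$ has weight $2k$. Since $\Phi$ is an automorphism of a local system, the same holds at every general point of $h(M)$.

From now on $Z$ is any support.

*Step 2: the $\alpha_j$ may be taken of weight 2.* In $H^1(U,Rh_*\overline{\mathbb Q}_\ell)$ write $\alpha_j=\alpha'_j+\alpha''_j$, where $\alpha_j'$ is the component of weight 2. Let $b'$ be a general point of $h(M)\cap U$. By Step 1, $\alpha_j''$ maps to zero in $H^1(M_{b'},\mathcal I)$. Hence $\iota_i(\alpha''_j)$ maps to zero in $H^0(M_{b'},\mathcal I)$.

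So the locally constant function $\iota_i(\alpha_j'')$ vanishes on the general fibres. These are dense in $M_U$, so it vanishes everywhere. Thus $\iota_i(\alpha_j')=\delta_{ij}$, and (10) holds with the $\alpha_j'$ in place of the $\alpha_j$.

*Step 3: $N^c$ has weights at least $2c$.* By (9), $N^c$ is primitive. By Lemma 6.1, $N^{2d-c}=\eta^sN^c$ has Hodge type $(d,d)$, so $N^c$ has type $(c,c)$. By (D), the rational form $\langle x,\eta^sy\rangle$ on $N^c$ is therefore **definite**.

The class $\eta\in H^2(X)$ has weights at most 4, by (W) and (G2). If $x,y\in W_{2c-1}N^c$, the weights of $x$ and of $\eta^sy$ add up to less than $4c+4s=4d$. By (11), $\langle x,\eta^sy\rangle=0$.

So $W_{2c-1}N^c$ is isotropic. It is defined over $\mathbb Q$ and the form is definite, so it is zero.

*Step 4: purity.* By Steps 2 and 3, $N^{2d-c}=\alpha'_1\cdots\alpha'_{2s}N^c$ has weights at least $2c+4s=4d-2c$. By (11), $N^c$ has weights at most $2c$. So $N^c$ has weight exactly $2c$. By (10), $N^k$ has weight $2c+2(k-c)=2k$. ∎

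### 6.3. Proof of Theorem A

The assertions about $d$ were proved in §6.1. Since $\Phi$ acts on $K$, it preserves $P$. By Theorem B it has weight $2k$ on
$$\mathrm{Gr}^P_kIH^m=H^{m-d-k}(B,\mathcal P^k).$$
So only even weights occur, and $P_k$ is the sum of the generalized eigenspaces of weight at most $2k$. By (G2) and (W), this sum is $W_{2k}=W_{2k+1}$. Both filtrations are rational, so the equality holds over $\mathbb Q$. ∎

### 6.4. Proof of Corollary C

Part (1) is relative hard Lefschetz combined with Theorem A.

For part (2), we have $K=Rh_*\mathbb Q$, and $\Phi$ preserves its product by (G1). Over $\overline{\mathbb Q}_\ell$, split $K$ according to the weights of $\Phi$. By Theorem B, the summand of weight $2k$ is isomorphic to $\mathcal P^k[-d-k]$. Weights add under cup product, so this splitting is multiplicative.

To descend to $\mathbb Q$, let $\mathbf H$ be the linear algebraic $\mathbb Q$-group of automorphisms of $K$ that preserve the product. The map $\mathbf H\to\prod_k\mathrm{Aut}(\mathcal P^k)$ has unipotent kernel. The splitting just constructed shows that the cocharacter $t\mapsto(t^k)_k$ lands in its image. An extension of $\mathbb G_m$ by a unipotent group splits over $\mathbb Q$, so this cocharacter lifts to $\mathbf H$ over $\mathbb Q$. The weight summands of the lift are the required $K_k$. ∎
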